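# The conjectures of Ivrii and Weyl for algebraic domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω ⊂ ℝⁿ, n ≥ 2, be a bounded domain whose boundary is smooth, connected and semialgebraic. We prove that its periodic billiard trajectories have measure zero, so that Weyl's two-term eigenvalue asymptotics holds for Ω. No convexity or genericity is assumed. We also prove Ivrii's conjecture, in all periods and dimensions, for piecewise algebraic boundaries whose top-degree form is not divisible by |x|². Plakhov's invisibility conjecture follows for both classes.

## 1. Introduction

Weyl conjectured that the eigenvalue counting function of the Laplacian on a smooth bounded domain Ω ⊂ ℝⁿ satisfies

$$
N(\lambda)=\frac{\omega_n|\Omega|}{(2\pi)^n}\lambda^{n/2}\mp\frac{\omega_{n-1}|\partial\Omega|}{4(2\pi)^{n-1}}\lambda^{(n-1)/2}+o\big(\lambda^{(n-1)/2}\big). \tag{1}
$$

Here $\omega_n$ is the volume of the unit ball, and the sign is − for Dirichlet and + for Neumann conditions. Ivrii [6] proved (1) for every smooth bounded domain whose periodic billiard trajectories have Liouville measure zero. He conjectured that this hypothesis always holds. Plakhov [10, Conjecture 8.2] made an analogous conjecture for exterior billiards: the *invisible* rays, which hit a body and finally leave along their original oriented line, have measure zero.

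### Previous results

Apart from explicitly integrable examples, the main known cases of Ivrii's conjecture are these.

* **All periods:** convex analytic domains (Vasiliev [15]), piecewise concave domains and polygons (see [13]), and a residual set of smooth domains (Petkov–Stojanov [9]).
* **Small periods:** period 3 (Rychlik [11], Stojanov [14], and Vorobets [16] in all dimensions), and period 4 in the plane (Glutsyuk–Kudryashov [4]).
* **Algebraic tables in the plane:** odd periods, for piecewise algebraic boundaries that avoid the two circular points at infinity (Glutsyuk [3], who also treats invisibility), and all periods for the generic curve of each degree (Weinreich [17]).

The 2026 survey [8, §7.4] lists (1) as open and names convex analytic domains and polygons as the classes where Ivrii's hypothesis has been verified.

### New results

As usual, we consider only trajectories whose reflections are transversal and occur at smooth boundary points. The others form a null set [13]. A trajectory with k ≥ 1 reflections, inside or outside Ω, is *returning* if its last oriented line equals its first. We call Ω *non-returning* if the first lines of returning trajectories have measure zero in the space of lines.

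Periodic trajectories and invisible rays are returning. Liouville measure is locally the product of the measure on lines and arclength. So a non-returning domain satisfies the conjectures of both Ivrii and Plakhov.

**Theorem A.** *Let n ≥ 2, and let Ω ⊂ ℝⁿ be a bounded domain whose boundary is a connected, semialgebraic $C^\infty$ hypersurface. Then Ω is non-returning. In particular, (1) holds for Ω.*

This covers the region bounded by any compact nonsingular component of any real algebraic hypersurface. Examples are solid tori of revolution, and all star-shaped domains whose radial function is a positive polynomial on the sphere. The complexified boundary may have arbitrary singularities.

The second theorem allows corners, holes and any number of algebraic pieces.

**Theorem B.** *Let n ≥ 2, and let Ω ⊂ ℝⁿ be a semialgebraic domain. Suppose ∂Ω ⊂ {P = 0}, where P is a real polynomial whose top-degree form is not divisible by $x_1^2+\dots+x_n^2$. Then Ω is non-returning.*

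For n = 2 this is Glutsyuk's hypothesis, so Theorem B settles the even periods left open in [3]. A nonzero form has finitely many quadratic factors up to scale. Hence **every semialgebraic domain satisfies Ivrii's conjecture for all but finitely many Euclidean structures on ℝⁿ, up to scale.**

The conjectures for general $C^\infty$ domains are not settled here.

### Method

We use the idea behind the work of Josse and Pène on caustics [7]. They treat reflection as a rational operation on complex lines. They then obtain global information about a caustic from leading terms along Puiseux branches at special places: flexes, singular points and isotropic lines.

We apply this to iterated reflection. A leading-term computation at a flex shows that the tangent lines of the mirror, reflected r times, cannot all be tangent to it again. For every r this gives a transposition in a monodromy group, and it follows that the variety of complex trajectories of length r is irreducible. A positive-measure set of returning trajectories would then force every complex trajectory of that length to return, which the same computation excludes.

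For Theorem B we degenerate to isotropic lines, as Glutsyuk did in [3]. We replace his parity obstruction by the perimeter.

## 2. Complex trajectories

Extend the dot product bilinearly to ℂⁿ. Let $\mathcal L$ be the variety of affine lines in ℂⁿ. It is smooth and irreducible of dimension 2n−2. The real lines in a proper algebraic subset of $\mathcal L$ have measure zero.

A *mirror* is a hypersurface V = {f = 0} ⊂ ℂⁿ with a smooth real point, where f is a real polynomial irreducible over ℂ. The set

$$V^\circ=\{p\in V:\nabla f(p)\cdot\nabla f(p)\ne0\}$$

is Zariski open and dense in V, and it contains all smooth real points. Reflection at $p\in V^\circ$ is

$$\rho_p(v)=v-2\,\frac{v\cdot\nabla f(p)}{\nabla f(p)\cdot\nabla f(p)}\,\nabla f(p).$$

It preserves the dot product and acts on the lines through p.

Let $I_V$ be the set of pairs (p, ℓ) such that ℓ meets V transversally at $p\in V^\circ$. It is smooth and irreducible, and reflection is an involution of it. The projection $I_V\to\mathcal L$ is a local biholomorphism whose fibres have at most deg V points.

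Given mirrors $V_1,\dots,V_r$, a *chain* is a sequence

$$(\ell_0,p_1,\ell_1,\dots,p_r,\ell_r),\qquad (p_j,\ell_{j-1})\in I_{V_j},\quad \ell_j=\rho_{p_j}\ell_{j-1}.$$

The chains form a quasi-projective variety $\mathcal C(V_1,\dots,V_r)$, an iterated fibre product of the $I_{V_j}$ over $\mathcal L$. Therefore:

> Each map $\ell_j:\mathcal C(V_1,\dots,V_r)\to\mathcal L$ is a local biholomorphism with finite fibres.

In particular, this variety is smooth of pure dimension 2n−2, and its connected and irreducible components coincide. Call a component *reflective* if $\ell_r=\ell_0$ identically on it.

Let Ω be semialgebraic. The (n−1)-dimensional irreducible components of the Zariski closure of ∂Ω are mirrors, which we call the mirrors of Ω. There is an algebraic set E ⊂ ℂⁿ of dimension at most n−2, containing their singular loci, outside which ∂Ω coincides locally with the real locus of one mirror. A real trajectory whose reflection points avoid E defines a chain.

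**Lemma 1.** *If no returning trajectory defines a chain on a reflective component, then Ω is non-returning.*

*Proof.* There are countably many finite sequences of mirrors of Ω. On a component that is not reflective, the equation $\ell_k=\ell_0$ defines a set of dimension less than 2n−2. Its image under $\ell_0$ also has dimension less than 2n−2.

It remains to consider trajectories that reflect at a point of E. The part before the first such point is a chain whose last line meets E. The lines meeting E form a set of dimension at most 2n−3. The same bound therefore holds for these chains and for their first lines. ∎

## 3. A criterion for irreducibility

Fix a mirror V of degree d ≥ 3. Let $Z_r\subset\mathcal C(V,\dots,V)$ be the Zariski open set of chains with r reflections and $p_j\ne p_{j+1}$ for 1 ≤ j < r. Real trajectories satisfy this condition.

Call a line *ordinary* if it meets V in exactly d distinct points of ℂⁿ. Call it a *simple tangent* if it meets V in exactly d−1 distinct points of ℂⁿ, one of which is a smooth point with intersection multiplicity two.

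Near a simple tangent, the two colliding intersection points satisfy an equation $(t-a(\ell))^2=b(\ell)$, by Weierstrass preparation. Translating the line transversally to V shows that the differential of b is nonzero. So a small loop around {b = 0} exchanges these two points and fixes the others.

**Proposition 2.** *Suppose that for every r ≥ 1 there is a chain in $Z_r$ with $\ell_0$ a simple tangent and $\ell_r$ ordinary. Then every $Z_r$ is irreducible, and $\ell_r\not\equiv\ell_0$ on it.*

*Proof.* The last assertion is immediate from the hypothesis.

Let $Z_r'\subset Z_r$ be the dense Zariski open set where $\ell_0$ and $\ell_r$ are ordinary and meet V only in $V^\circ$. It carries two coverings of degree d−1, with fibres

$$P_r^-=(\ell_0\cap V)\setminus\{p_1\},\qquad P_r^+=(\ell_r\cap V)\setminus\{p_r\}.$$

Reversal of chains exchanges them. The total space of $P_r^+$ is a dense Zariski open subset of $Z_{r+1}$. Recall that removing a proper algebraic subset from a smooth connected variety does not change the monodromy group of a covering.

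We prove by induction that $Z_r$ is irreducible and that $P_r^-$ has monodromy group $S_{d-1}$.

For r = 1 we use the classical argument for the Galois group of a linear section (compare [5]). The monodromy group of ℓ ∩ V over the ordinary lines is 2-transitive, because V × V is irreducible. It contains a transposition, because a simple tangent exists. So it is $S_d$. The variety $Z_1=I_V$ is irreducible, and the monodromy group of $P_1^-$ is a point stabilizer $S_{d-1}$.

Assume the assertion for r. Let

$$G\subset S_{d-1}\times S_{d-1}$$

be the joint monodromy group of $(P_r^-,P_r^+)$. By induction and reversal, both projections of G are onto.

Take the chain given by the hypothesis. Near it, $\ell_0$ is a local coordinate and $\ell_r$ stays ordinary. A small loop around {b = 0}, perturbed to lie in $Z_r'$, gives an element (τ, 1) ∈ G with τ a transposition. Conjugating by elements of G gives (τ′, 1) for every transposition τ′. Hence

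$$S_{d-1}\times\{1\}\subset G.$$

Since G is transitive on the fibre of $P_r^+$, the variety $Z_{r+1}$ is irreducible. Over a dense Zariski open set, $P_{r+1}^-$ is the pullback of $P_r^-$. Its monodromy group is thus the first projection of the stabilizer in G of a point of $P_r^+$. That stabilizer contains $S_{d-1}\times\{1\}$, which completes the induction. ∎

## 4. Iterated reflection near a flex

We verify the hypothesis of Proposition 2 under either of the following conditions on V.

**(P)** n = 2, and in some Euclidean coordinates V has a Puiseux branch

$$y=cx^m+\text{higher powers of }x,\qquad c\in\mathbb C\setminus\{0\},$$

where m ≥ 3 is an odd integer. The origin may be a singular point of V.

**(H)** n ≥ 3, and some real line $\ell_*$ meets V with multiplicity three at a smooth real point, and also meets V at d−3 further distinct points of ℂⁿ.

Each condition implies d ≥ 3.

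**Proposition 3.** *Under (P) or (H), for every r ≥ 1 there is a chain in $Z_r$ with $\ell_0$ a simple tangent and $\ell_r$ ordinary.*

The proof occupies the rest of this section. In case (H), put m = 3.

### 4.1. The leading-order model

Consider the real curve $Y=X^m$, with the rule that a line of slope s arriving at X = a leaves with slope

$$2ma^{m-1}-s. \tag{2}$$

Let $L_0$ be the tangent line at X = −1, namely Y = mX + m − 1, with slope $s_0=m$. The function $X^m-mX-(m-1)$ is negative at 0 and strictly convex for X > 0. So it has a unique positive zero $a_1$, and $s_0<ma_1^{m-1}$.

Suppose that $L_{j-1}$ meets the curve at $a_j>0$ with slope $s_{j-1}<ma_j^{m-1}$. Its reflection $L_j$ under (2) has slope $s_j>ma_j^{m-1}$. By strict convexity and superlinear growth, $L_j$ meets the curve at a unique $a_{j+1}>a_j$, and $s_j<ma_{j+1}^{m-1}$. We obtain an infinite sequence of transversal reflections at

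$$0<a_1<a_2<\cdots.$$

For r ≥ 1 write $L_r$ as $Y=s_rX-h_r$. This is a chord through two points with positive abscissae, so $s_r>0$ and $h_r>0$. Put

$$t_r=\frac{mh_r}{(m-1)s_r},\qquad \gamma_r=\frac{h_r}{(m-1)t_r^m}.$$

Then $L_r$ is tangent to $Y=\gamma_rX^m$ at $X=t_r>0$. For $a_r<X<a_{r+1}$, convexity gives

$$X^m<s_rX-h_r\le\gamma_rX^m.$$

Therefore

$$\gamma_r>1\qquad(r\ge1). \tag{3}$$

### 4.2. Realizing the model on V

In case (P), V has finitely many Puiseux branches of the form $y=cx^m+\cdots$ at the origin, for the given m. **Choose one, y = g(x), with |c| maximal.** It is a convergent series in $x^{1/q}$ for some integer q ≥ 1.

In case (H), take Euclidean coordinates $(x,w,y)\in\mathbb R\times\mathbb R^{n-2}\times\mathbb R$ centred at the triple contact point, with $\ell_*$ the x-axis and {y = 0} the tangent hyperplane. Locally V is a holomorphic graph y = g(x, w). Here g vanishes to order at least two at the origin, and $g(x,0)=cx^3+O(x^4)$ with c ≠ 0. Put q = 1.

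In both cases set $\varepsilon=\eta^q$ and rescale:

$$x=\varepsilon X,\qquad w=c\varepsilon^mW,\qquad y=c\varepsilon^mY.$$

The variables w and W are absent in case (P). The graph becomes Y = Γ(η, X, W), where Γ is holomorphic up to and including η = 0, and

$$\Gamma(0,X,W)=X^m.$$

In case (P) this holds near each of $X=-1,a_1,\dots,a_r$, after choosing a branch of $X^{1/q}$ there. In case (H) it holds on any bounded set. Indeed, a monomial $x^iw^J$ of g with |J| ≥ 1 has i + |J| ≥ 2, so it acquires the positive power $\varepsilon^{i+3|J|-3}$.

Put $\delta=c\varepsilon^{m-1}$. In the new coordinates the metric is proportional to $dX^2+\delta^2(dW^2+dY^2)$. Reflection in the graph is therefore

$$
u\longmapsto u-2\,\frac{u_Y-\Gamma_Xu_X-\Gamma_W\cdot u_W}{1+\delta^2\Gamma_X^2+\Gamma_W\cdot\Gamma_W}\,\big(-\delta^2\Gamma_X,\,-\Gamma_W,\,1\big), \tag{4}
$$

where $u=(u_X,u_W,u_Y)$ and subscripts on Γ denote derivatives. This formula is holomorphic at η = 0. There it sends (1, 0, s) to $(1,0,2mX^{m-1}-s)$, which is rule (2).

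Let $\ell_0(\eta)$ be the line tangent to the graph at X = −1, W = 0, with direction $(1,0,\Gamma_X)$. Apply the implicit function theorem and (4) successively at $a_1,\dots,a_r$. This gives points $p_j(\eta)$ and lines $\ell_j(\eta)$ that are holomorphic in η in the rescaled coordinates. At η = 0 they are the points and lines of the model, in the plane W = 0.

For small η ≠ 0, the $p_j(\eta)$ are distinct smooth points of V. In case (P) smoothness holds because singular points are isolated. The points lie in $V^\circ$ because the denominator in (4) is nonzero, and the reflections are transversal. So we have a chain in $Z_r$.

### 4.3. End of the proof in case (H)

In the original coordinates, $\ell_0(\eta)$ and $\ell_r(\eta)$ tend to $\ell_*$. Each therefore has d−3 simple intersections with V away from the origin.

The line $\ell_0(\eta)$ also has the tangency at X = −1 and the intersection $p_1(\eta)$. The total multiplicity is at most d, so it is a simple tangent.

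The cubic $X^3-s_rX+h_r$ has the three distinct roots $a_r$, $a_{r+1}$ and $-a_r-a_{r+1}$. So $\ell_r(\eta)$ has three distinct intersections with V near the origin, and it is ordinary.

### 4.4. End of the proof in case (P)

In characteristic zero, all but finitely many tangent lines of an irreducible nonlinear plane curve are simple. The slope of $\ell_0(\eta)$ is a nonconstant holomorphic function of η. Hence $\ell_0(\eta)$ is a simple tangent for all small η ≠ 0.

In the original coordinates, $\ell_r(\eta)$ has the equation y = A(η)x − B(η), where

$$A=c\varepsilon^{m-1}\big(s_r+O(\eta)\big),\qquad B=c\varepsilon^m\big(h_r+O(\eta)\big).$$

The envelope of this family is a branch of the r-th caustic of the tangent lines. It is given by

$$x=\frac{B'(\eta)}{A'(\eta)}=\varepsilon\big(t_r+O(\eta)\big),\qquad y=Ax-B=c\varepsilon^m\big(\gamma_rt_r^m+O(\eta)\big). \tag{5}$$

Suppose that $\ell_r(\eta)$ is non-ordinary for all small η ≠ 0. A non-ordinary line is tangent to V, passes through a singular point of V, or passes through a point of V at infinity. By the identity theorem, the whole family lies either in one pencil or in the dual curve of V.

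It does not lie in a pencil, since both its slope and its envelope are nonconstant. So it lies in the dual curve, and by biduality its envelope lies in V.

By (5), V then contains points tending to the origin with $y/x^m\to c\gamma_r$. Hence V has a Puiseux branch $y=c\gamma_rx^m+\cdots$. By (3), this contradicts the maximality of |c|. So $\ell_r(\eta)$ is ordinary for some arbitrarily small η ≠ 0. This proves Proposition 3. ∎

## 5. Proof of Theorem A

Put M = ∂Ω. A semialgebraic $C^\infty$ submanifold is real analytic [1, §8.1]. Some nonzero polynomial vanishes on M. Since M is connected and analytic, one of its irreducible complex factors f vanishes on M.

No nonempty open subset of M lies in a complex variety of dimension at most n−2. Hence f is proportional to its conjugate, so we may take f real. For the same reason, ∇f ≠ 0 on a dense open subset of M. Thus V = {f = 0} is the only mirror of Ω.

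Note also that M contains no line segment. Otherwise, being closed and analytic, it would contain the entire line.

**Lemma 4.** *If Ω is not convex, then V satisfies (P) or (H).*

*Proof.* If n = 2, the curvature of M changes sign at some point. There M is an analytic graph $y=cx^m+\cdots$ with m ≥ 3 odd, which is (P). Assume from now on that n ≥ 3.

*Step 1: saddle points.* The Gauss–Kronecker curvature of M is analytic, and it is nonzero at a point farthest from the origin. So it is nonzero on a dense open set. If the second fundamental form were definite throughout that set, all sectional curvatures of M would be nonnegative. A compact connected Euclidean hypersurface of dimension at least two with nonnegative sectional curvatures bounds a convex body [12, 2].

Hence there is a nonempty open set U ⊂ M on which ∇f ≠ 0 and the second fundamental form is nondegenerate and indefinite.

*Step 2: lines of triple contact.* Let

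$$F=\{(p,v)\in U\times S^{n-1}: Df_p(v)=0,\ D^2f_p(v,v)=0\}.$$

This set is nonempty, by indefiniteness. At (p, v) ∈ F put

$$\nu=\nabla f(p),\qquad \mu=\operatorname{Hess}f(p)\,v,\qquad \kappa=D^3f_p(v,v,v).$$

Both ν and μ lie in $v^\perp$. They are linearly independent, because the second fundamental form is nondegenerate. The linearized equations of F, for $\dot p\in\mathbb R^n$ and $\dot v\in v^\perp$, are

$$\nu\cdot\dot p=0,\qquad \mu\cdot\dot p+\nu\cdot\dot v=0,\qquad D^3f_p(v,v,\dot p)+2\mu\cdot\dot v=0. \tag{6}$$

They are independent, so F is an analytic manifold.

If κ vanished identically on F, the vector field $(\dot p,\dot v)=(v,0)$ would be tangent to F, and M would contain a segment. We may therefore restrict to the nonempty open subset of F where κ ≠ 0. There the line p + tv has contact of order exactly three with V at t = 0.

*Step 3: variations of these lines.* Write $\dot p=\xi+\sigma v$ with $\xi\perp v$. Since κ ≠ 0, the third equation in (6) only determines σ. Thus $(\xi,\dot v)$ ranges over all solutions in $v^\perp\times v^\perp$ of

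$$\nu\cdot\xi=0,\qquad \mu\cdot\xi+\nu\cdot\dot v=0.$$

We claim that for α, β ∈ ℂ with β ≠ 0,

$$(\xi,\dot v)\mapsto\alpha\xi+\beta\dot v\quad\text{maps the complexified solution space onto } v^\perp\otimes\mathbb C. \tag{7}$$

Given $z\in v^\perp\otimes\mathbb C$, choose ξ with ν·ξ = 0 and μ·ξ = −(ν·z)/β. This is possible because ν and μ are independent. Then $\dot v=(z-\alpha\xi)/\beta$ gives a solution mapping to z.

*Step 4: the other intersections.* By (7) with (α, β) = (0, 1), the map (p, v) ↦ v is a submersion. So on a smaller open subset of F the top-degree form of f is nonzero at v, and t ↦ f(p + tv) has degree d.

Shrink once more, to a small connected open set where the number of distinct complex roots is maximal. There the roots are analytic functions of (p, v) with constant multiplicities.

Let t(p, v) be a nonzero root, and put Φ = p + t(p, v)v ∈ V. Modulo ℂv, the differential of Φ is $\xi+t\dot v$. By (7), the image of the complexified differential maps onto ℂⁿ/ℂv.

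The holomorphic extension of Φ thus has rank n−1. So Φ does not take all its values in the singular locus of V. Where its value is a smooth point, the image of the differential is the tangent hyperplane of V. This hyperplane maps onto ℂⁿ/ℂv, so it does not contain v. Hence the root is simple.

All nonzero roots are therefore simple, which is (H). ∎

*Proof of Theorem A.* Suppose that Ω is not convex. By Lemma 4 and Propositions 3 and 2, each $Z_k$ is irreducible and $\ell_k\not\equiv\ell_0$ on it. So $Z_k$ meets no reflective component. Every chain defined by a real trajectory lies in some $Z_k$, and Lemma 1 shows that Ω is non-returning.

The convex case is Vasiliev's theorem [15]. We recall the argument. Since M contains no segment, Ω is strictly convex. The billiard map T is then an analytic self-map of the connected manifold of strictly inward unit vectors along M. If its k-periodic points had positive measure, $T^k$ would be the identity. The perimeter of the orbits would be a positive constant, by the first-variation formula (8) below. But near a point where the second fundamental form is definite, almost tangent trajectories have their first k chords arbitrarily short. This is a contradiction. An exterior ray reflects at most once from a convex body, so it cannot be returning.

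Finally, (1) follows from Ivrii's theorem. ∎

## 6. Proof of Theorem B

A line is *isotropic* if its direction v satisfies v·v = 0. The isotropic lines form a hypersurface of $\mathcal L$, of dimension 2n−3. Reflection preserves isotropy.

The polynomial of each mirror of Ω divides P, so its top-degree form is not divisible by v·v. That form therefore vanishes identically on no component of the cone {v·v = 0}. For n ≥ 3 this is because the cone is irreducible. For n = 2 it is because the form is real and the two components are conjugate.

**Lemma 5.** *Let $V_1,\dots,V_k$ be mirrors of Ω, with repetitions allowed. Every component of $\mathcal C(V_1,\dots,V_k)$ contains a chain whose first line is isotropic.*

*Proof.* Let $d_j=\deg V_j$. Call an isotropic line *bad for $V_j$* unless it meets $V_j$ transversally in $d_j$ distinct points of $V_j^\circ$. A bad line is of at least one of three types.

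1. The top-degree form vanishes at its direction. Such lines depend on at most (n−3) + (n−1) parameters.
2. It meets $V_j\setminus V_j^\circ$. Such lines depend on at most (n−2) + (n−2) parameters.
3. It is tangent to $V_j$ at a point of $V_j^\circ$. The dot product is nondegenerate on the tangent hyperplane there, so such lines depend on at most (n−1) + (n−3) parameters.

For n = 2, the first and third types do not occur. In every case the bad lines form a set of dimension at most 2n−4.

The maps $\ell_j$ have finite fibres. So, for 0 ≤ j < k, the chains in $\mathcal C(V_1,\dots,V_j)$ whose last line is bad for $V_{j+1}$ form a set of dimension at most 2n−4. (For j = 0 a chain is just a line.) Choose an isotropic line $\ell_*$ that is not the first line of any of them.

Exactly $e=d_1\cdots d_k$ chains start with $\ell_*$, and no line starts more than e chains. These e chains have disjoint connected neighbourhoods, each mapped biholomorphically by $\ell_0$ onto one neighbourhood U of $\ell_*$. These neighbourhoods must exhaust $\ell_0^{-1}(U)$.

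The image of any component under $\ell_0$ contains a nonempty Zariski open set, so it meets U. The component therefore meets, and hence contains, one of the e neighbourhoods. ∎

*Proof of Theorem B.* By Lemma 1, it suffices to show that no returning trajectory lies on a reflective component. Suppose that one lies on such a component X.

For a chain in X, choose a direction vector $v_0$ of $\ell_0$, and put $v_j=\rho_{p_j}v_{j-1}$ and $p_{k+1}=p_1$. Since $\ell_k=\ell_0$, there are unique scalars $\tau_j$ with

$$p_{j+1}-p_j=\tau_jv_j\qquad(1\le j\le k).$$

The quantity

$$Q=(\tau_1+\dots+\tau_k)^2\,(v_0\cdot v_0)$$

does not change when $v_0$ is rescaled. It is thus a holomorphic function on X, the square of the signed perimeter.

Near the given real trajectory, normalize $v_0\cdot v_0=1$, with $v_0$ pointing in the direction of motion at that trajectory. Then $v_k=\pm v_0$, and the sign is + by continuity. Differentiating $\tau_j=v_j\cdot(p_{j+1}-p_j)$ and using $v_j\cdot dv_j=0$ gives

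$$d\sum_{j=1}^k\tau_j=\sum_{j=1}^k(v_{j-1}-v_j)\cdot dp_j=0, \tag{8}$$

because $v_{j-1}-v_j$ is normal to $V_j$ at $p_j$. So Q is constant on an open subset of X, and hence on X. By Lemma 5, this constant is zero.

On the real trajectory, however, $\sum_j\tau_jv_j=0$ and $v_k=v_0$. Therefore

$$\sum_{j=1}^k\tau_j=\sum_{j=1}^{k-1}\tau_j\,(1-v_j\cdot v_0).$$

Here $\tau_1,\dots,\tau_{k-1}$ are positive lengths and the $v_j$ are real unit vectors. The first reflection is transversal, so $v_1\ne v_0$. This forces k ≥ 2 and makes the first term positive, while the other terms are nonnegative. Thus Q > 0, a contradiction. ∎

## References

1. J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
2. M. do Carmo, E. Lima, Isometric immersions with semi-definite second quadratic forms, *Arch. Math.* 20 (1969).
3. A. Glutsyuk, On odd-periodic orbits in complex planar billiards, *J. Dyn. Control Syst.* 20 (2014); arXiv:1309.1849.
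4. A. Glutsyuk, Yu. Kudryashov, No planar billiard possesses an open set of quadrilateral trajectories, *J. Mod. Dyn.* 6 (2012).
5. J. Harris, Galois groups of enumerative problems, *Duke Math. J.* 46 (1979).
6. V. Ivrii, Second term of the spectral asymptotic expansion of the Laplace–Beltrami operator on manifolds with boundary, *Funct. Anal. Appl.* 14 (1980), 98–106.
7. A. Josse, F. Pène, On the degree of caustics by reflection, arXiv:1201.0621.
8. D. Krejčiřík, Spectral geometry: old questions and new answers, arXiv:2609.28602.
9. V. Petkov, L. Stojanov, On the number of periodic reflecting rays in generic domains, *Ergodic Theory Dynam. Systems* 8 (1988).
10. A. Plakhov, *Exterior Billiards*, Springer, 2012.
11. M. Rychlik, Periodic points of the billiard ball map in a convex domain, *J. Differential Geom.* 30 (1989), 191–205.
12. R. Sacksteder, On hypersurfaces with no negative sectional curvatures, *Amer. J. Math.* 82 (1960).
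13. Yu. Safarov, D. Vassiliev, *The Asymptotic Distribution of Eigenvalues of Partial Differential Operators*, AMS, 1997.
14. L. Stojanov, Note on the periodic points of the billiard, *J. Differential Geom.* 34 (1991), 835–837.
15. D. Vasiliev, Two-term asymptotics of the spectrum of a boundary value problem under an interior reflection of general form, *Funct. Anal. Appl.* 18 (1984).
16. Ya. Vorobets, On the measure of the set of periodic points of a billiard, *Math. Notes* 55 (1994).
17. M. Weinreich, Algebraic billiards in the Fermat hyperbola, arXiv:2406.16172.
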